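\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\inv}{^{-1}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\theenumi}{\roman{enumi}}

\title[Lattices in products have no asymptotic cut-points]
{Finitely generated lattices in products have no asymptotic cut-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every finitely generated lattice in a product of two non-compact locally
compact groups has linear divergence, so none of its asymptotic cones has a
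cut-point. This answers a question of Caprace, Dahmani and Guirardel. The proof
also shows that irreducible lattices in products of compactly generated groups
are finitely generated, undistorted, integrable and weakly cocompact.
\end{abstract}

\maketitle

A cut-point in an asymptotic cone is one of the weakest forms of negative
curvature that a finitely generated group can display. Cocompact lattices in
products of non-compact groups never have one, because they are quasi-isometric
to the product. For non-uniform lattices this argument is not available.
Caprace, Dahmani and Guirardel~\cite{CDG} proved that twin building lattices
have no asymptotic cut-points, and asked whether the same is true of all
finitely generated lattices in products. The answer is positive.

\begin{thm}\label{thm:cut-point}
Let $\Gamma$ be a finitely generated lattice in a product of two or more
non-compact locally compact groups. Then no asymptotic cone of $\Gamma$ has a
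cut-point.
\end{thm}

Thus $\Gamma$ has one end and contains no Morse element. Nothing else is
assumed about the factors, and the lattice need not be irreducible. We deduce
Theorem~\ref{thm:cut-point} from a linear bound on the \textbf{divergence} of
$\Gamma$, which is Theorem~\ref{thm:divergence} below.

The proof in~\cite{CDG} uses the combinatorics of twin buildings and the fact,
due to Caprace and R\'emy~\cite{CR}, that twin building lattices are
\textbf{undistorted}: their word metric is quasi-isometric to the restriction
of a word metric $d$ of the ambient group. Most of our work goes into showing
that non-distortion is a general phenomenon. Call a lattice in a product
\textbf{irreducible} if its projection to each factor is dense.

\begin{thm}\label{thm:irreducible}
Let $\Gamma$ be an irreducible lattice in a product
$G=G_1\times\dots\times G_k$ of $k\geq 2$ non-compact, compactly generated
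locally compact groups. Then:
\begin{enumerate}
\item $\Gamma$ is finitely generated and undistorted in $G$;
\item for some $\alpha>0$, the function $x\mapsto e^{\alpha d(x,\Gamma)}$ is
integrable on $\Gamma\bs G$;
\item $\Gamma$ is weakly cocompact;
\item $\Gamma$ is $p$-integrable for every $p\in[1,\infty)$.
\end{enumerate}
\end{thm}

Here \textbf{weakly cocompact} means that the representation of $G$ on the
space $L^2_0(\Gamma\bs G)$ of functions of mean zero has no almost invariant
vectors. The lattice is \textbf{$p$-integrable} if it has a Borel fundamental
domain $\mathcal D$ such that, for each $g\in G$, the word length of the element
$\chi(x,g)\in\Gamma$ defined by $xg\in\chi(x,g)\mathcal D$ is an $L^p$ function
of $x\in\mathcal D$. Properties of this kind appear as hypotheses on
non-uniform lattices in the rigidity theorems of \cite{Shalom,Monod,GKM}.

Earlier results concern particular ambient groups. For higher rank semi-simple
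groups, non-distortion is the theorem of Lubotzky--Mozes--Raghunathan~\cite{LMR};
see \cite{Rag89} for finite generation in positive characteristic. Linear
divergence was obtained for several families of arithmetic groups by
Dru\c tu--Mozes--Sapir~\cite{DMS}. The geometry of arithmetic groups has since
been described in much greater detail by Leuzinger--Young~\cite{LY} and
K\"ohl~\cite{Kohl}, and we claim no novelty in that case. The
preprint~\cite{TW} of Thomas and Wortman treats assertion~(i) for products of
sphere-transitive groups of tree automorphisms. Assertion~(iv) for Kac--Moody
lattices is due to R\'emy~\cite{Remy}. A spectral gap criterion for products,
with additional hypotheses, is given by Bader--Gelander--Levit~\cite{BGL},
while (iii) can fail for a lattice acting on a single tree~\cite{BL}. The
method of~\cite{CDG} also applies to Kac--Moody groups over infinite fields;
these are not lattices and are not considered here.

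The main idea is the following. For an irreducible lattice in a product of two
groups, the distance from a point to the lattice can be measured by moving in
the first factor only. Since the second factor commutes with the first, the
equidistribution of a random walk on the second factor, on a single compact set
and without any rate, forces a uniform drift out of the cusps. This gives a
Lyapunov function of the type used by Eskin and Margulis~\cite{EM}. We then join
two lattice points by a path in six pieces whose two coordinates take turns in
avoiding a ball, a scheme borrowed from~\cite{CDG}. The use of random paths to
stay near a lattice comes from~\cite{LY}. The idea of returning to the thick
part by moving in another factor appears in~\cite{TW}.

\medskip
A closed subgroup $\Gamma$ of $G$ is called \textbf{cofinite} if $\Gamma\bs G$
carries a $G$-invariant probability measure. All measures, including product
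measures, are Radon measures, so that second countability is never needed.

\subsection*{A remark on irreducibility}

Let $\Gamma\leq H\leq G$ be closed subgroups with $\Gamma$ cofinite in $G$. Then
$\Gamma$ is cofinite in $H$ and $H$ is cofinite in $G$
\cite[Lemma~1.6]{Rag72}. By uniqueness, the three invariant probability
measures are related by
\begin{equation}\label{eq:stages}
\int_{\Gamma\bs G}f=\int_{H\bs G}\Big(\int_{\Gamma\bs H}f(zy)\,dz\Big)dy .
\end{equation}
Recall also that a group containing a lattice is unimodular, and that both
unimodularity and non-compactness pass to cofinite subgroups.

Let $\Gamma$ be as in Theorem~\ref{thm:cut-point}. After grouping the factors,
there are exactly two of them. By the above, the closures $H_+$ and $H_-$ of
the two projections of $\Gamma$ are non-compact, and $\Gamma$ is an irreducible
lattice in $H_+\times H_-$. Each $H_\pm$ is compactly generated, since it has a
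dense finitely generated subgroup. It is therefore enough to study the
divergence of irreducible lattices in products of two compactly generated
groups.

This change of ambient group is needed in order to use non-distortion: for
instance, $\SL_2(\ZZ)\times\SL_2(\ZZ)$ is distorted in
$\SL_2(\RR)\times\SL_2(\RR)$.

\subsection*{Depth along one factor}

In this subsection and the next three, $G=G_+\times G_-$ is a product of two
non-compact, compactly generated, unimodular groups, and $\Gamma$ is a cofinite
closed subgroup with dense projection to each of them. We allow $\Gamma$ to be
non-discrete for the sake of an induction on the number of factors. We view
$G_\pm$ as commuting subgroups of $G$, and write $x=(x_+,x_-)$. The group $G$
acts on the right on $\Omega=\Gamma\bs G$, preserving a probability measure
$\mu$. Functions on $\Omega$ are identified with left $\Gamma$-invariant
functions on $G$.

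Fix an open, relatively compact, symmetric identity neighbourhood $Q_\pm$
generating $G_\pm$, and put $Q=Q_+\times Q_-$. Let $|x|$ be the word length with
respect to $Q$ and let $d(x,y)=|x\inv y|$, so that $|x|=\max\{|x_+|,|x_-|\}$.
A \textbf{path} in $G$ is a finite sequence whose consecutive terms are at
distance at most $1$. Being non-compact, $G_+$ and $G_-$ contain geodesic paths
of every length. We set
$$\delta(x)=d(x,\Gamma).$$
A random element is \textbf{uniform} in $Q$ or $Q_\pm$ if its law is the
normalized Haar measure of that set. The letter $C$ denotes positive constants
which depend only on $G$, $\Gamma$ and $Q$, and may change from line to line.

\begin{lem}\label{lem:density}
Let $x\in G$ and let $u$ be uniform in $Q$. The law of $\Gamma xu$ has a density
$p_x$ with respect to $\mu$, and $p_x\leq Ce^{C\delta(x)}$.
\end{lem}

\begin{proof}
The law only depends on $\Gamma x$, so we may assume that $|x|=\delta(x)$. By
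Weil's integration formula, for suitably normalized Haar measures the density is
$$p_x(\Gamma y)=\vol_\Gamma(\Gamma\cap xQy\inv)/\vol_G(Q).$$
If $\Gamma\cap xQy\inv$ contains an element $\gamma$, then its right translate by
$\gamma\inv$ lies in $xQ^2x\inv\subseteq Q^{2\delta(x)+2}$. Since $\Gamma$ is
unimodular, it remains to see that $\vol_\Gamma(\Gamma\cap Q^n)$ grows at most
exponentially. Choose a finite set $F$ with $Q^2\subseteq FQ$. Then
$Q^n\subseteq F^{n-1}Q$, and by left invariance
$\vol_\Gamma(\Gamma\cap gQ)\leq\vol_\Gamma(\Gamma\cap Q^2)<\infty$ for all
$g\in G$.
\end{proof}

Note that this proof uses neither the product structure nor the projections.

Since $\Gamma$ projects densely to $G_-$, the increasing open sets
$\Gamma Q_-Q_+^n$, $n\geq1$, cover $G$. We define the \textbf{depth} of $x\in G$
and its sublevel sets by
$$\varphi(x)=\min\{n\geq 1\mid x\in\Gamma Q_-Q_+^n\},
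\qquad Z_m=\{\varphi\leq m\}.$$

\begin{lem}\label{lem:depth}
There is an integer $L\geq1$ such that the following hold for all $x\in G$.
\begin{enumerate}
\item $|\varphi(xg)-\varphi(x)|\leq|g|$ for $g\in G_+$, and
$|\varphi(xh)-\varphi(x)|\leq L|h|$ for $h\in G_-$.
\item $\delta(x)\leq\varphi(x)\leq 1+(L+1)\delta(x)$.
\item If $\varphi(x)\geq m$ for an integer $m\geq1$, there is $z\in Z_m$ such that
$$\varphi(xh)-\varphi(x)\leq\varphi(zh)-m\qquad\text{for all }h\in G_-.$$
\end{enumerate}
\end{lem}

\begin{proof}
The first half of (i) is clear. As $Q_-^2$ is relatively compact, it lies in
$\Gamma Q_-Q_+^L$ for some $L$. Then
$\Gamma Q_-Q_+^nQ_-\subseteq\Gamma Q_-Q_+^{n+L}$, which gives the second half.
Assertion (ii) follows from the inclusion $Q_-Q_+^n\subseteq Q^n$, from (i), and
from $\varphi(1)=1$. For (iii), write $x=zg$ with $z\in\Gamma Q_-Q_+^m$ and
$g\in Q_+^{\varphi(x)-m}$. For $h\in G_-$ we have $xh=zhg$, whence
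$\varphi(xh)\leq\varphi(zh)+\varphi(x)-m$.
\end{proof}

Assertion (iii) is the key point. It bounds the effect of $G_-$ on points of
arbitrarily large depth by its effect on points of depth at most $m$.

\subsection*{Recurrence of the walk on the other factor}

Let $u_1,u_2,\dots$ be independent and uniform in $Q_-$, and put
$w_t=u_1\cdots u_t$. Define $Pf(x)=\EE f(xu_1)$, so that $P^tf(x)=\EE f(xw_t)$.
The law of $u_1$ is symmetric, hence $P$ is a self-adjoint contraction of
$L^2(\Omega)$.

\begin{lem}\label{lem:equi}
Let $\psi\geq0$ be a non-decreasing function on the positive integers such that
$\psi(\varphi+1)\in L^2(\Omega)$. Then for every $m\geq1$,
$$\limsup_{t\to\infty}\ \sup_{z\in Z_m}\EE\,\psi\big(\varphi(zw_t)\big)
\leq\int_\Omega\psi(\varphi+1)\,d\mu .$$
\end{lem}

\begin{proof}
By strict convexity, a vector of $L^2(\Omega)$ fixed by $P^2$ is fixed by the
support of the law of $w_2$. This support contains $Q_-$, so the vector is
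$G_-$-invariant. It is then given by a locally integrable function on $G_+$
which is left invariant under the projection of $\Gamma$. That projection is
dense, so the function is constant. By the spectral theorem, it follows that
$P^tf\to\int f\,d\mu$ in $L^2(\Omega)$ for every $f\in L^2(\Omega)$.

Take $f=\psi(\varphi+1)$, and let $u$ be uniform in $Q_+$ and independent of
the walk. By Lemma~\ref{lem:depth}(i) we have
$\psi(\varphi(zw_{t+1}))\leq f(zw_{t+1}u)$. Moreover
$zw_{t+1}u=z(uu_1)u_2\cdots u_{t+1}$, and $uu_1$ is uniform in $Q$. Therefore
$$\EE\,\psi\big(\varphi(zw_{t+1})\big)\leq\int p_z\,P^tf\,d\mu
\leq\int f\,d\mu+\|p_z\|_2\,\Big\|P^tf-\int f\,d\mu\Big\|_2 .$$
By Lemma~\ref{lem:density}, the norms $\|p_z\|_2$ are bounded for $z\in Z_m$.
\end{proof}

We apply this lemma twice: first to a bounded function, to show that the cusps
are exponentially small, and then to an exponential.

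\begin{lem}\label{lem:drift}
There are $\alpha>0$ and integers $m,T\geq1$ such that the function
$V=e^{\alpha\varphi}$ belongs to $L^2(\Omega)$ and satisfies
$$P^TV\leq\tfrac12V\ \text{ outside }Z_m,
\qquad P^TV\leq\tfrac12e^{\alpha m}\ \text{ on }Z_m .$$
\end{lem}

\begin{proof}
Choose $m_0$ with $\mu\{\varphi+1\geq m_0\}<\frac14$. Lemma~\ref{lem:equi},
applied to the indicator function of $[m_0,\infty)$, provides $t\geq1$ such that
$\PP\big(\varphi(zw_t)\geq m_0\big)\leq\frac14$ for all $z\in Z_{m_0}$. By
Lemma~\ref{lem:depth}(iii),
\begin{equation}\label{eq:down}
\PP\big(\varphi(xw_t)\geq\varphi(x)\big)\leq\tfrac14
\qquad\text{whenever }\varphi(x)\geq m_0 .
\end{equation}
Let $\xi\in\Omega$ have law $\mu$ and be independent of the walk, and put
$\xi'=\xi w_t$. Since $P^t$ is self-adjoint, the pairs $(\xi,\xi')$ and
$(\xi',\xi)$ have the same law. Furthermore $|\varphi(\xi)-\varphi(\xi')|\leq Lt$.
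For $s\geq m_0$, two applications of \eqref{eq:down} give
\begin{align*}
\tfrac34\,\mu\{\varphi\geq s+Lt\}
&\leq\PP\big(s\leq\varphi(\xi')<\varphi(\xi)\big)\\
&=\PP\big(s\leq\varphi(\xi)<\varphi(\xi')\big)
\leq\tfrac14\,\mu\{\varphi\geq s\}.
\end{align*}
Thus $\mu\{\varphi\geq s\}$ decays exponentially, and
$V=e^{\alpha\varphi}\in L^2(\Omega)$ for some $\alpha>0$.

Now choose $m$ with $e^\alpha\int V\,d\mu<\frac12e^{\alpha m}$.
Lemma~\ref{lem:equi}, applied to $\psi(s)=e^{\alpha s}$, provides $T\geq1$ such
that $P^TV\leq\frac12e^{\alpha m}$ on $Z_m$. If $x\notin Z_m$ and $z\in Z_m$ is
given by Lemma~\ref{lem:depth}(iii), then
$P^TV(x)\leq V(x)e^{-\alpha m}P^TV(z)\leq\frac12V(x)$.
\end{proof}

\subsection*{Pushing points out of the cusps}

A random walk need not move at linear speed, as the case $G_-=\ZZ$ shows. In
order to go around balls, we shall extend it by a geodesic.

\begin{lem}\label{lem:push}
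There is a constant $M$ with the following property. For every integer $n\geq1$
and each sign $\varepsilon$, there are an integer $N\leq Mn$ and a random path
$1=\omega_0,\omega_1,\dots,\omega_N$ in $G_\varepsilon$ such that:
\begin{enumerate}
\item $\EE\,\delta(x\omega_t)^2\leq M(1+\delta(x)^2)$ for all $x\in G$ and all
$t\leq N$;
\item $\EE\,\delta(x\omega_N)^2\leq M$ for all $x\in G$ with $\delta(x)\leq n$;
\item $\PP(|y\omega_N|\geq n)\geq\frac12$ for all $y\in G_\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry we may take $\varepsilon=-$. Let $\alpha,m,T,V$ be as in
Lemma~\ref{lem:drift}. For a random variable $Y\geq0$ and a number $s\geq0$, the
inequality $\max\{Y-s,0\}^2\leq2\alpha^{-2}e^{\alpha(Y-s)}$ shows that
\begin{equation}\label{eq:moment}
\|Y\|_2\leq s+\alpha\inv\big(2e^{-\alpha s}\,\EE e^{\alpha Y}\big)^{1/2}.
\end{equation}

Iterating $P^TV\leq\frac12V+\frac12e^{\alpha m}$, we get
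$P^{jT}V\leq2^{-j}V+e^{\alpha m}$. In addition, $P^tV\leq e^{\alpha LT}V$ for
$t<T$. With $\beta=(\log2)/(\alpha T)$, it follows that
$$\EE\,e^{\alpha\varphi(xw_t)}\leq C\big(e^{\alpha(\varphi(x)-\beta t)}+1\big)$$
for all $t\geq0$. Since $\delta\leq\varphi$, we deduce from \eqref{eq:moment} that
\begin{equation}\label{eq:walk}
\|\delta(xw_t)\|_2\leq C+\max\{\varphi(x)-\beta t,\,0\}.
\end{equation}

Next let $g\in G_-$ be arbitrary, and let $u$ and $u'$ be independent and
uniform in $Q_-$ and $Q_+$ respectively. We have
$\delta(xug)\leq\delta(xu'ug)+1$. Lemma~\ref{lem:density} and the invariance of
$\mu$ yield
$$\EE\,e^{\alpha\delta(xug)}\leq e^\alpha\int p_x(y)V(yg)\,d\mu(y)
\leq Ce^{C\delta(x)} .$$
By \eqref{eq:moment} again,
\begin{equation}\label{eq:jump}
\|\delta(xug)\|_2\leq C(1+\delta(x)),
\end{equation}
with a constant which does not depend on $g$.

Put $K=\lceil(1+(L+1)n)/\beta\rceil$ and $N=K+1+2n$. Fix a geodesic path
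$1=g_0,g_1,\dots,g_{2n}$ in $G_-$, and let $\eta\in\{0,1\}$ be a fair coin
independent of the walk. Define
$$\omega_t=w_t\quad(0\leq t\leq K),\qquad
\omega_{K+1+j}=w_Ku_{K+1}g_j^{\,\eta}\quad(0\leq j\leq2n).$$
Applying \eqref{eq:jump} conditionally on $w_K$ and $\eta$, we find that
$$\EE\,\delta(x\omega_t)^2\leq C\big(1+\EE\,\delta(xw_K)^2\big)
\qquad\text{for }K<t\leq N.$$
Together with \eqref{eq:walk} and Lemma~\ref{lem:depth}(ii), this proves (i).
It also proves (ii), because $\delta(x)\leq n$ implies $\varphi(x)\leq\beta K$.
Finally, once the walk is given, the two possible values of $y\omega_N$ are at
distance $2n$ from each other. One of them has length at least $n$, whence (iii).
\end{proof}

\subsection*{A detour in six pieces}

The next statement will give both non-distortion and linear divergence.

\begin{prop}\label{prop:detour}
There is an integer $D\geq1$ such that, for all $a,b\in\Gamma$ and every integer
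$n\geq\max\{1,d(a,b)\}$, there is a sequence
$a=\gamma_0,\gamma_1,\dots,\gamma_\ell=b$ in $\Gamma$ with
\begin{equation}\label{eq:energy}
\sum_{j=1}^{\ell}\big(1+d(\gamma_{j-1},\gamma_j)^2\big)\leq Dn
\end{equation}
and $|\gamma_j|\geq\min\{|a_+|,|b_-|,n\}-\sqrt{Dn}$ for all $j$.
\end{prop}

\begin{proof}
Let $(\omega^+_t)$ and $(\omega^-_t)$ be independent random paths in $G_+$ and
$G_-$ given by Lemma~\ref{lem:push} for the integer $n$. Call their endpoints
$v\in G_+$ and $w\in G_-$. Let $(\sigma^\pm_t)$ be a geodesic path in $G_\pm$
from $a_\pm$ to $b_\pm$. We form a random path $x_0,\dots,x_\ell$ from $a$ to $b$
out of the following pieces, of which the fourth and the sixth are run backwards.
$$\begin{array}{c|l|l}
\text{piece}&\text{vertices}&\text{last vertex}\\ \hline
1&(a_+,\ a_-\omega^-_t)&(a_+,\ a_-w)\\
2&(\sigma^+_t,\ a_-w)&(b_+,\ a_-w)\\
3&(b_+\omega^+_t,\ a_-w)&(b_+v,\ a_-w)\\
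4&(b_+v,\ a_-\omega^-_t)&(b_+v,\ a_-)\\
5&(b_+v,\ \sigma^-_t)&(b_+v,\ b_-)\\
6&(b_+\omega^+_t,\ b_-)&(b_+,\ b_-)
\end{array}$$
Its length $\ell$ is not random, and is at most $(4M+2)n$.

We claim that $\EE\,\delta(x_j)^2\leq M(1+M)$ for every $j$. The vertices of
pieces 1 and 6 are $a\omega^-_t$ and $b\omega^+_t$, and
Lemma~\ref{lem:push}(i) applies with $\delta(a)=\delta(b)=0$. Those of pieces 2
and 5 are $(\sigma^+_t,a_-)w$ and $(b_+,\sigma^-_t)v$. The points
$(\sigma^+_t,a_-)$ and $(b_+,\sigma^-_t)$ are within distance $n$ of $a$, so
Lemma~\ref{lem:push}(ii) applies. In particular the corner $y=(b_+,a_-)$
satisfies $\EE\,\delta(yw)^2\leq M$ and $\EE\,\delta(yv)^2\leq M$. The vertices of
piece 3 are $(yw)\omega^+_t$. Applying Lemma~\ref{lem:push}(i) conditionally on
$w$, we get
$$\EE\,\delta(yw\omega^+_t)^2\leq M\big(1+\EE\,\delta(yw)^2\big)\leq M(1+M).$$
The vertices $(yv)\omega^-_t$ of piece 4 are treated in the same way, and the
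claim is proved.

By Markov's inequality, there is a constant $C$ such that
\begin{equation}\label{eq:sum}
\sum_{j=0}^\ell\big(1+\delta(x_j)^2\big)\leq Cn
\end{equation}
with probability at least $\frac45$. By Lemma~\ref{lem:push}(iii) and
independence, we have both $|a_-w|\geq n$ and $|b_+v|\geq n$ with probability at
least $\frac14$. Fix an outcome for which all three inequalities hold. Along
each piece one coordinate is constant: it is $a_+$ on piece 1, $a_-w$ on pieces
2 and 3, $b_+v$ on pieces 4 and 5, and $b_-$ on piece 6. Hence
$|x_j|\geq\min\{|a_+|,|b_-|,n\}$ for all $j$.

Choose $\gamma_j\in\Gamma$ with $d(x_j,\gamma_j)=\delta(x_j)$. Then
$\gamma_0=a$, $\gamma_\ell=b$, and
$$d(\gamma_{j-1},\gamma_j)\leq1+\delta(x_{j-1})+\delta(x_j),
\qquad|\gamma_j|\geq|x_j|-\delta(x_j).$$
Both conclusions now follow from \eqref{eq:sum}.
\end{proof}

\subsection*{Finite generation and distortion}

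\begin{proof}[Proof of Theorem~\ref{thm:irreducible}]
The group $G$ is unimodular. We prove (i)--(iii) by induction on $k$, for all
cofinite closed subgroups $\Gamma$ with dense projections in a unimodular
product. In this generality, (i) is to be read with compact generation in place
of finite generation.

\smallskip
\emph{Two factors.} Let $S=\Gamma\cap Q^{2D}$. This set is relatively compact
in $\Gamma$, hence finite if $\Gamma$ is discrete. Let $d_S$ be the associated
word distance on $\Gamma$, which a priori may be infinite. We show by induction
on $n=d(a,b)$ that
$$d_S(a,b)\leq2D\,d(a,b)\qquad\text{for all }a,b\in\Gamma .$$
This is trivial for $n=0$. For $n\geq1$, take the sequence provided by
Proposition~\ref{prop:detour}, and call its $j$-th step long if
$d(\gamma_{j-1},\gamma_j)>2D$. By \eqref{eq:energy}, the lengths of the long
steps add up to at most $Dn/(2D)=n/2$. The induction hypothesis thus applies to
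each of them, and together they contribute at most $Dn$ to $d_S(a,b)$. There are
at most $Dn$ other steps, and each contributes at most $1$. This proves the
inequality. As $d\leq2D\,d_S$ on $\Gamma$, assertion (i) follows.

Assertion (ii) follows from Lemma~\ref{lem:drift}, since $\delta\leq\varphi$.

For (iii), let $m,T,V$ be as in Lemma~\ref{lem:drift}. Let $\xi$ have law $\mu$
and be independent of the walk, and put $\xi'=\xi w_T$. If $f\in L^2(\Omega)$
vanishes on $Z_m$, then the Cauchy--Schwarz inequality and the symmetry of
$(\xi,\xi')$ give
\begin{equation}\label{eq:schur}
|\langle P^Tf,f\rangle|\leq\EE|f(\xi)f(\xi')|
\leq\EE\Big(|f(\xi)|^2\,\frac{V(\xi')}{V(\xi)}\Big)\leq\tfrac12\|f\|_2^2 .
\end{equation}
Suppose that $(f_n)$ is an almost invariant sequence of unit vectors in
$L^2_0(\Omega)$. Its weak limit points are invariant, so $f_n\to0$ weakly. The
averages $\bar f_n(x)=\int f_np_x\,d\mu$ of $f_n$ over $Q$ satisfy
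$\|\bar f_n-f_n\|_2\to0$. By Lemma~\ref{lem:density}, they tend to $0$ pointwise
and boundedly on $Z_m$. Hence the restriction of $f_n$ to $Z_m$ tends to $0$ in
norm. Since $\langle P^Tf_n,f_n\rangle\to1$, this contradicts \eqref{eq:schur}.

\smallskip
\emph{More factors.} Let $k\geq3$, let $H'$ be the closure of the projection of
$\Gamma$ to $G_2\times\dots\times G_k$, and put $H=G_1\times H'$. The induction
hypothesis applies to $H'$, so (i)--(iii) hold for $H\leq G$. In particular $H'$
is compactly generated. It is also unimodular and non-compact, so the case of
two factors gives (i)--(iii) for $\Gamma\leq H$. It remains to check that the
three properties are transitive.

For (i) this is clear. For (ii), use \eqref{eq:stages}. The inner integral may
be computed with a representative $y$ such that $|y|=d(y,H)$, and then
$d(zy,\Gamma)\leq d(z,\Gamma)+d(y,H)$.

For (iii) the argument is standard; compare \cite[\S III.1]{Margulis}. The space
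$L^2_0(\Gamma\bs G)$ is the direct sum of $L^2_0(H\bs G)$ and of the
representation induced from $\pi=L^2_0(\Gamma\bs H)$. The latter consists of maps
$F\colon G\to L^2_0(\Gamma\bs H)$ with $F(hy)=\pi(h)F(y)$ for $h\in H$. Suppose
that it contains an almost invariant sequence of unit vectors $F_n$. The
functions $\|F_n(\cdot)\|$ are almost invariant in $L^2(H\bs G)$, so they converge
to $1$. By Lemma~\ref{lem:density}, the uniform measure on $Q$ projects to a
measure of bounded density on $H\bs G$. Hence the mean of $\|F_n\|^2$ over $Q$
tends to $1$, and
$$\int_Q\int_B\|F_n(y')-F_n(y)\|^2\,dy'\,dy\longrightarrow0$$
for every compact set $B\subset G$, as one sees by writing $y'=yg$. Let $v_n$ be
the mean of $F_n$ over $Q$, so that $\pi(h)v_n$ is its mean over $hQ$. It
follows that $\|v_n\|\to1$, and that $\|\pi(h)v_n-v_n\|\to0$ uniformly on
compact subsets of $H$. This contradicts (iii) for $\Gamma\leq H$.

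\smallskip
\emph{Integrability.} Let $\Gamma$ be discrete again. We deduce (iv) from (i)
and (ii) as in \cite[\S2]{Shalom} and \cite[Appendix~A]{CR}. Enumerate $\Gamma$,
take any Borel fundamental domain, and replace each of its points $x$ by the
first translate $\gamma x$ of minimal length. This yields a Borel fundamental
domain $\mathcal D$ on which $|x|=d(x,\Gamma)$. For $x\in\mathcal D$ we then have
$$|\chi(x,g)|\leq|xg|+d(xg,\Gamma)\leq2d(x,\Gamma)+2|g|.$$
By (i), the word length of $\chi(x,g)$ in $\Gamma$ is at most a constant times
the right-hand side, which has moments of all orders by (ii).
\end{proof}

\subsection*{Divergence}

Let $\dist$ be the metric of the Cayley graph of $\Gamma$ with respect to any
finite generating set. Given $a,b,c\in\Gamma$, consider the infimum of the
lengths of the paths from $a$ to $b$ that stay outside the open ball of radius
$\frac12\dist(c,\{a,b\})$ around $c$. In the notation of \cite{DMS}, the
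\textbf{divergence function} $\Div_0(n;\frac12)$ is the supremum of this
quantity over all triples with $\dist(a,b)\leq n$.

Suppose that this function has a linear upper bound, and take three distinct
points of an asymptotic cone, represented by sequences $(a_i)$, $(b_i)$ and
$(c_i)$. The corresponding paths from $a_i$ to $b_i$, rescaled and parametrized
at constant speed, are uniformly Lipschitz. Their ultralimit joins the first two
points and misses the third. Theorem~\ref{thm:cut-point} therefore follows from
the next result.

\begin{thm}\label{thm:divergence}
Let $\Gamma$ be a finitely generated lattice in a product of two or more
non-compact locally compact groups. Then $\Div_0(n;\frac12)=O(n)$.
\end{thm}

\begin{proof}
By the remark on irreducibility, we may assume that $\Gamma<G_+\times G_-$ is as
in Proposition~\ref{prop:detour}. By Theorem~\ref{thm:irreducible}(i), there is
$\lambda\geq1$ with $\lambda\inv d\leq\dist\leq\lambda d$ on $\Gamma$.

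Let $a,b,c\in\Gamma$ with $a\neq b$. After a translation, $c=1$. Put
$n=\dist(a,b)$ and $r=\dist(1,\{a,b\})$. If $r\geq n$, a geodesic from $a$ to $b$
avoids the open ball of radius $\frac r2$ around $1$. So assume that $r<n$. Then
$a$ and $b$ are within distance $2n$ of $1$. Set $R=\kappa n$, where
$\kappa\geq2$ is an integer to be chosen independently of $a$ and $b$.

We first move away from $1$. The Cayley graph is infinite, locally finite and
vertex-transitive, so some bi-infinite geodesic passes through $a$. Let
$s=\dist(1,a)$. One of the two rays of this geodesic issuing from $a$ avoids the
open ball of radius $\frac s2$ around $1$. Indeed, two points of that ball are
less than $s$ apart, while each is more than $\frac s2$ away from $a$. Follow this
ray for $2R$ steps, up to a vertex $a'$, and define $b'$ from $b$ in the same way.
Both $\dist(1,a')$ and $\dist(1,b')$ lie between $R$ and $3R$.

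Fix an integer $A\geq3\lambda$. For a sign $\varepsilon$, say that
$\gamma\in\Gamma$ is \textbf{of type $\varepsilon$} if
$$|\gamma_\varepsilon|\geq R/\lambda\qquad\text{and}\qquad|\gamma|\leq AR .$$
Each of $a'$ and $b'$ is of at least one type. If $A$ is large enough,
independently of $R$, then both types occur in $\Gamma$. To see this, pick
$h\in G_-$ with $|h|=R+1$ and $\gamma\in\Gamma$ with
$h\in\gamma Q_-Q_+^{\varphi(h)}$. Then $|\gamma_-|\geq R$, and
$|\gamma|\leq|h|+\varphi(h)\leq1+(L+1)(R+1)$ by Lemma~\ref{lem:depth}(i). The
other sign is symmetric.

Consider now an element of type $+$ and an element of type $-$. Apply
Proposition~\ref{prop:detour} to them with the integer $2AR$, and join
consecutive terms of the resulting sequence by geodesics of the Cayley graph. By
\eqref{eq:energy}, each of these geodesics has length at most
$\lambda\sqrt{2ADR}$, and the whole path has length at most $2\lambda ADR$. Its
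distance from $1$ is at least
$$\lambda\inv\Big(\frac R\lambda-\sqrt{2ADR}\Big)-\lambda\sqrt{2ADR}.$$
Since $R\geq\kappa$, we can choose $\kappa\geq2\lambda^2$, depending only on
$\lambda$, $A$ and $D$, so that this quantity is at least
$R/(2\lambda^2)\geq n>r$.

If $a'$ and $b'$ are of opposite types, one such path joins them. Otherwise they
have a common type, and we join each of them to one and the same element of the
other type. Adding the segments from $a$ to $a'$ and from $b'$ to $b$, we obtain
a path from $a$ to $b$ which avoids the open ball of radius $\frac r2$ around $1$
and has length at most $4\kappa(1+\lambda AD)\,n$.
\end{proof}

\end{document}
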